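\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}

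\title[Resonances of Anosov representations]{Trace formula and sharp counting
for the resonances of Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a trace formula relating the resonance variety of an Anosov
representation, which is a hypersurface of $\CC^r$, to the Jordan projections of
its conjugacy classes. This answers a question of Guedes Bonthonneau, Lefeuvre
and Weich. For every Anosov representation of a free group or a closed surface
group, in particular for every Hitchin representation, we prove that the volume
of the resonance variety in the ball of radius $R$ has exact order
$R^{2d+2r-1}$, where $d$ is the dimension of the flag manifold.
\end{abstract}

\maketitle

\section{Introduction}

The Pollicott-Ruelle resonances $z$ of the geodesic flow of a convex cocompact
hyperbolic surface are tied to the lengths $\ell$ of the primitive closed
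geodesics by the identity
\begin{equation}\label{eqn:intro1}
\sum_z e^{zt}=\sum_\ell\sum_{k\geq 1}\frac{\ell}{4\sinh^2(k\ell/2)}\,
\delta_{k\ell}\, ,
\end{equation}
valid in the sense of distributions for $t>0$. These resonances are the zeros of
$$
D(z)=\prod_{j\geq 1}Z(z+j)\, ,
$$
where $Z$ is the Selberg zeta function. The order of magnitude of their number is
also known. The resonances of the Laplacian, which give the spectral zeros of
$Z$, number $\asymp R^2$ in the disc of radius $R$, by a theorem of Guillop\'e
and Zworski \cite{GZ1}, and $D$ has $\asymp R^3$ zeros there.

In a semisimple group $G$ of higher rank, the role of convex cocompact groups is
played by the subgroups $\Gamma$ that are Anosov with respect to a parabolic
subgroup $P=MAN$. The length of a geodesic becomes a vector $\lambda(\gamma)$, the
Jordan projection, in the Lie algebra $\fa\cong\RR^r$ of $A$. Building on the
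flows of Delarue, Monclair and Sanders \cite{DMS1,DMS2}, Guedes Bonthonneau,
Lefeuvre and Weich \cite{GLW} have attached a resonance spectrum to $\Gamma$. It is
a complex hypersurface $\sigma\subset\fa_\CC^*$, so for $r\geq 2$ there is no
discrete set over which to sum. They ask in \cite[\S 1.6]{GLW} whether a trace
formula can still hold.

We show that it does. Let $\varphi\in\fa^*$ be a unit linear form which is positive
on the limit cone of $\Gamma$. For a test function $h$ supported in
$\{\varphi>0\}$, with Laplace transform $\hat h$, we have
\begin{equation}\label{eqn:intro2}
\frac{1}{(2\pi)^{r-1}}\int_{\varphi^\perp}\
\sum_{s\in\sigma\cap(i\theta+\CC\varphi)}\hat h(s)\, d\theta
=\sum_{\gamma}\sum_{k\geq 1}
\frac{\varphi(\lambda(\gamma))\,h(k\lambda(\gamma))}{|\det(1-\cP_\gamma^k)|}\, ,
\end{equation}
where $\gamma$ runs over the primitive conjugacy classes and $\cP_\gamma$ is the
linearized Poincar\'e map (theorem \ref{thm:trace}). Thus the sum in
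(\ref{eqn:intro1}) becomes an absolutely convergent integral over a subset of
$\sigma$ of half its real dimension.

The counting function of the resonances becomes the volume of $\sigma$, taken with
multiplicities. Our second result gives its order of magnitude. If $\Gamma$ is a
non-abelian free group or the fundamental group of a closed orientable surface of
genus at least $2$, then for every $G$, every $P$ and every Anosov embedding of
$\Gamma$,
\begin{equation}\label{eqn:intro3}
\vol\big(\sigma\cap\{|s|\leq R\}\big)\asymp R^{2d+2r-1},\qquad d=\dim G/P
\end{equation}
(theorem \ref{thm:volume}). No genericity is assumed. For the remaining Anosov
subgroups we prove the upper bound up to a factor $R^\epsilon$, but only a weaker
lower bound (theorem \ref{thm:tube}).

\medskip

When $r=1$, the trace formula and the upper bound belong to the theory of
dynamical determinants of analytic and Gevrey flows, developed by Ruelle \cite{R},
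Rugh \cite{Ru}, Fried \cite{F1,F2} and J\'ez\'equel \cite{J1,J2}. We deduce
(\ref{eqn:intro2}) from the growth estimate of \cite{J2} and from the
Poisson-Newton formula of Mu\~noz and P\'erez Marco \cite{MP}, applied on complex
lines. The general lower bounds for flows, such as that of Jin and Zworski
\cite{JZ}, are far from the upper bounds. The closest precedents for
(\ref{eqn:intro3}) concern real hyperbolic manifolds: they are \cite{GZ1} and its
extension by Perry \cite{Pe} to convex cocompact manifolds of non-zero Euler
characteristic. We know of no earlier estimate of the volume of $\sigma$ for
$r\geq 2$.

On hyperbolic manifolds the Selberg zeta function has zeros of topological origin
at the negative integers (see Patterson and Perry \cite{PP}, and Bunke and Olbrich
\cite{BO} for the cohomological interpretation). For the modular group, such zeros
are related to polynomial eigenfunctions of the transfer operator \cite{CM}. We find
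zeros of this kind in any rank. We write the determinant in terms of a transfer
operator on the tangent bundle of the complex flag manifold. At the points of a
lattice, this operator preserves large finite dimensional representations of $G$,
and $\sigma$ acquires points of multiplicity $\gg R^{2d}$. A potential theoretic
argument converts these real points into volume away from the real subspace.

\section{Dirichlet series in several variables}\label{sec:dirichlet}

Let $\fa$ be a Euclidean space of dimension $r\geq 1$, and let $\cL\subset\fa$ be a
closed convex cone containing no line. We denote by $\cL^\circ\subset\fa^*$ the open
cone of linear forms which are positive on $\cL\setminus\{0\}$. We consider
functions of $s\in\fa^*_\CC$ of the form
\begin{equation}\label{eqn:D}
D(s)=\exp\Big(-\sum_{j\geq 1}b_j\,e^{-s(\lambda_j)}\Big),
\end{equation}
where $b_j\in\RR$, $\lambda_j\in\cL\setminus\{0\}$, $|\lambda_j|\to\infty$, and
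$\sum|b_j|e^{-C|\lambda_j|}<\infty$ for some $C$. The series converges absolutely
in a convex open tube, and
\begin{equation}\label{eqn:limit}
\lim_{t\to+\infty}D(\beta+t\varphi+i\theta)=1\, ,
\end{equation}
uniformly for $\theta\in\fa^*$ and for $(\beta,\varphi)$ in compact subsets of
$\fa^*\times\cL^\circ$.

The growth of $D$ can be read on lines with real directions. The argument is the
classical one of Hartogs and Lelong (see \cite{LG}).

\begin{lemma}\label{lem:lines}
Let $\beta\in\fa^*$ be a point of the tube of convergence. Assume that, for all
$\varphi$ in a non-empty open subset of $\cL^\circ$, the function
$z\mapsto D(\beta+z\varphi)$ extends to an entire function of order $\leq n$. Then
$D$ extends to an entire function of order $\leq n$ on $\fa^*_\CC$.
\end{lemma}

\begin{proof}
Near $s=0$ write $D(\beta+s)=\sum Q_j(s)$, with $Q_j$ a homogeneous polynomial of
degree $j$. Let $n'>n$. For each $\varphi$ in the open set we have
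$|Q_j(\varphi)|\leq C_\varphi\,j^{-j/n'}$ for $j\geq 1$. By Baire's theorem this
holds with a single constant on some cube of $\fa^*$. By Bernstein's inequality,
applied in each variable, a polynomial of degree $j$ which is bounded by $1$ on
this cube is bounded by $C^j$ on the unit ball of $\fa_\CC^*$. Hence
$|Q_j(s)|\leq (C'|s|)^jj^{-j/n'}$, and $\sum Q_j$ is entire of order $\leq n'$.
\end{proof}

For an entire function $F\not\equiv 0$ and a Borel set $B\subset\fa^*_\CC$, let
$V_F(B)$ be the $(2r-2)$-dimensional volume of the divisor of $F$ in $B$, with
multiplicities. For $r=1$ it is the number of zeros in $B$. The Poincar\'e-Lelong
formula gives
\begin{equation}\label{eqn:PL}
\Delta\log|F|=2\pi V_F\, .
\end{equation}
We write $B_R=\{|s|\leq R\}$, and we say that $F$ \emph{has growth $n$} if
$\log|F(s)|\leq C(1+|s|)^n$.

\begin{lemma}\label{lem:upper}
If $F$ has growth $n$, then $V_F(B_R)=O(R^{n+2r-2})$. If a quotient of two
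functions of growth $n$ is entire, then it has growth $n$.
\end{lemma}

\begin{proof}
The sub-mean inequality at a point where $F\neq 0$, together with the upper bound
on $F$, gives $\int_{B_R}\big|\log|F|\big|=O(R^{n+2r})$. For the first claim, test
(\ref{eqn:PL}) against a cut-off function at scale $R$. An entire quotient satisfies
the same integral bound, and the sub-mean inequality turns it into a pointwise
upper bound.
\end{proof}

In the opposite direction, it is enough to find many zeros on one line. We use
limits of rescaled subharmonic functions, as in Azarin's theory \cite{Az}.

\begin{proposition}\label{prop:lower}
Assume that $D$ is entire of growth $n>0$. Let $\beta\in\fa^*$ and
$\omega\in\cL^\circ$ be such that $f(z)=D(\beta+z\omega)$ has at least $cR^n$ zeros
in $|z|\leq R$, for some $c>0$ and all large $R$. Then for every open convex cone
$\cU\subset\fa^*$ containing $\omega$ there is $c'>0$ such that, for all large $R$,
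$$
V_D\big(\{s\in B_R\ |\ \Im s\in\cU\}\big)\geq c'R^{n+2r-2}\, .
$$
\end{proposition}

\begin{proof}
Suppose that this volume is $o(R_k^{n+2r-2})$ along a sequence $R_k\to\infty$. The
subharmonic functions
$$
u_k(s)=R_k^{-n}\log|D(\beta+R_ks)|
$$
are uniformly bounded above on compact sets. By (\ref{eqn:limit}) they tend to $0$
locally uniformly on the tube $\{\Re s\in\cL^\circ\}$. By \cite[Theorem 4.1.9]{H},
after passing to a subsequence, $u_k$ converges in $L^1_{loc}$ to a subharmonic
function $u$, and $\limsup u_k\leq u$ everywhere.

Let $B=\{|s|<1/2,\ \Im s\in\cU\}$. By (\ref{eqn:PL}), the mass of $\Delta u_k$ in $B$
is
$$
2\pi R_k^{-n-2r+2}\,V_D(\beta+R_kB)\longrightarrow 0\, .
$$
So $u$ is harmonic on the convex open set $B$. This set meets the tube, where $u=0$.
Therefore $u=0$ on $B$. Since the $b_j$ are real, $u_k(\bar s)=u_k(s)$. Taking
$0<\epsilon<1/(2|\omega|)$, we get
$$
\limsup_k u_k(\epsilon e^{i\vartheta}\omega)\leq 0\, ,\qquad
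\vartheta\notin\pi\ZZ\, .
$$
By Fatou's lemma, the mean of $\log|f|$ on the circle $|z|=\epsilon R_k$ is at most
$o(R_k^n)$. Now $f\not\equiv 0$ by (\ref{eqn:limit}), and Jensen's formula shows that
this mean is at least $c\,(\epsilon R_k/2)^n\log 2-O(1)$. This is a contradiction.
\end{proof}

\section{Poisson formula}\label{sec:poisson}

In this section $D$ is a function of the form (\ref{eqn:D}) which is entire of order
$\leq n$. Fix $\varphi\in\cL^\circ$ with $|\varphi|=1$, let $\varphi^\perp\subset\fa^*$ be
its orthogonal complement, and let $\beta\in\fa^*$. The set
$\{\Re s\in\beta+\RR\varphi\}$ is the disjoint union of the complex lines
$\beta+i\theta+\CC\varphi$, $\theta\in\varphi^\perp$. We define a positive measure on
the zero set of $D$ by
$$
\nu_{\varphi,\beta}=\frac{1}{(2\pi)^{r-1}}\int_{\varphi^\perp}\
\sum_{z}\delta_{\beta+i\theta+z\varphi}\ d\theta\, ,
$$
where $z$ runs over the zeros of $z\mapsto D(\beta+i\theta+z\varphi)$, repeated
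according to their multiplicity. For $h\in C_c^\infty(\fa)$ we put
$$
\hat h(s)=\int_\fa h(x)\,e^{s(x)}\,dx\, .
$$

\begin{lemma}\label{lem:measure}
There are $t_0$ and $C$, locally uniform in $\beta$, such that all the zeros above
satisfy $\Re z\leq t_0$, and $\nu_{\varphi,\beta}(B_R)\leq CR^{n+r}$ for $R\geq 1$. If
$h$ is supported in $\{\varphi>0\}$, then $\hat h$ is
$\nu_{\varphi,\beta}$-integrable, and its integral depends continuously on $h$.
\end{lemma}

\begin{proof}
By (\ref{eqn:limit}) there is $t_0$ with $|D(\beta+i\theta+z\varphi)|\geq 1/2$ for
$\Re z\geq t_0$. For $|\theta|\leq R$, Jensen's formula centered at $z=t_0$ shows that
the line contains $O(R^{n+1})$ zeros in $B_R$. Integrating in $\theta$ we get the bound.

For $s$ in the support of $\nu_{\varphi,\beta}$ and $x$ in the support of $h$ we have
$|e^{s(x)}|\leq e^{\beta(x)+t_0\varphi(x)}$. Integration by parts then gives
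$|\hat h(s)|\leq C_N\|h\|_{C^N}(1+|s|)^{-N}$ for every $N$, where $C_N$ depends on $h$
only through its support.
\end{proof}

\begin{definition}
The distribution of the divisor of $D$, in the direction $\varphi$, is the
distribution on the half-space $\{\varphi>0\}\subset\fa$ given by
$$
\langle W_{\varphi,\beta}(D),h\rangle=\int\hat h\ d\nu_{\varphi,\beta}\, .
$$
\end{definition}

To compute it we need the Poisson-Newton formula in one variable
\cite[Theorem 4.1]{MP}. Let $f(z)=\exp(-\sum c_je^{-t_jz})$, with $c_j\in\CC$ and
$0<t_j\to\infty$, the series being absolutely convergent in a half-plane. If $f$ is
entire of finite order, then
\begin{equation}\label{eqn:PN}
\sum_{f(z)=0}\ \int_0^\infty g(t)\,e^{zt}\,dt=\sum_j c_j\,t_j\,g(t_j)\, ,\qquad
g\in C_c^\infty(]0,\infty[)\, .
\end{equation}
(If $f$ is constant, both sides vanish.)

\begin{theorem}\label{thm:poisson}
For every $\beta\in\fa^*$ we have, as distributions on $\{\varphi>0\}$,
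$$
W_{\varphi,\beta}(D)=\sum_j b_j\,\varphi(\lambda_j)\,\delta_{\lambda_j}\, .
$$
\end{theorem}

\begin{proof}
Replacing $h$ by $e^\beta h$ and $b_j$ by $e^{-\beta(\lambda_j)}b_j$, we may assume
$\beta=0$. Use orthogonal coordinates $x=(t,y)$, with $t=\varphi(x)$ and
$y\in\ker\varphi$, and write $\lambda_j=(t_j,y_j)$. For $\theta\in\varphi^\perp$ put
$$
g_\theta(t)=\int h(t,y)\,e^{i\theta(y)}\,dy\, ,
$$
so that $\hat h(i\theta+z\varphi)=\int g_\theta(t)e^{zt}\,dt$. We apply (\ref{eqn:PN}) to
$f(z)=D(i\theta+z\varphi)$, for which $c_j=b_je^{-i\theta(y_j)}$, and we get
$$
\sum_z\hat h(i\theta+z\varphi)=\sum_j b_j\,t_j\,e^{-i\theta(y_j)}g_\theta(t_j)\, .
$$
The right hand side involves a finite set of indices, independent of $\theta$. The
result follows by integrating in $\theta$ and using Fourier inversion.
\end{proof}

\section{Anosov representations}\label{sec:anosov}

Let $G$ be a non-compact connected semisimple real algebraic group, and let $P=MAN$ be
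a proper parabolic subgroup with its Langlands decomposition. Let $\fa$ and $\fn$ be
the Lie algebras of $A$ and $N$, let $\cF=G/P$, and put
$$
r=\dim\fa\, ,\qquad d=\dim\cF\, ,\qquad
2\rho(x)=\tr(\operatorname{ad}x|_\fn)\quad(x\in\fa)\, .
$$
The chamber $\fa_+\subset\fa$ is the open cone where all the roots of $\fn$ are
positive, and $\fa_+^*\subset\fa^*$ is its image under the Killing form. The elements of
$\fa_+^*$ are positive on $\overline{\fa_+}\setminus\{0\}$.

Let $\Gamma<G$ be a torsion-free, non-elementary $P$-Anosov subgroup (see
\cite{GW,KLP}). It is a hyperbolic group, and there is a continuous equivariant map
$\xi:\partial\Gamma\to\cF$. We shall use the expansion property, which is one of the
characterizations in \cite{KLP}: for a quasi-geodesic ray $(g_n)$ from $1$ to
$x\in\partial\Gamma$,
\begin{equation}\label{eqn:expansion}
|d(g_n^{-1})v|\geq c\,e^{cn}|v|\, ,\qquad v\in T_{\xi(x)}\cF\, ,
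\end{equation}
where $c>0$ depends on the ray only through its quasi-geodesic constants.

Every $\gamma\in\Gamma\setminus\{1\}$ has a unique attracting fixed point $gP\in\cF$. The
Jordan projection $\lambda(\gamma)\in\fa_+$ is defined by
$g^{-1}\gamma g\in Me^{\lambda(\gamma)}N$. Let $J_\gamma$ be the derivative of $\gamma$ at
this point, so that $|\det J_\gamma|=e^{-2\rho(\lambda(\gamma))}$. We put
$\cP_\gamma=J_\gamma\oplus J_\gamma^{-1}$ and, for $0\leq m\leq 2d$,
\begin{equation}\label{eqn:weight}
w_m(\gamma)=\frac{\tr\Lambda^m\cP_\gamma}{|\det(1-\cP_\gamma)|}
=\frac{e^{-2\rho(\lambda(\gamma))}\,\tr\Lambda^m\cP_\gamma}{\det(1-J_\gamma)^2}\, .
\end{equation}
The dynamical determinant in degree $m$ is
\begin{equation}\label{eqn:euler}
D_m(s)=\prod_\gamma E_\gamma(s)\, ,\qquad
E_\gamma(s)=\exp\Big(-\sum_{k\geq 1}\frac{w_m(\gamma^k)}{k}\,
e^{-ks(\lambda(\gamma))}\Big),
\end{equation}
where the product is over the primitive conjugacy classes. Since $|\lambda(\gamma)|$ is
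comparable to the stable word length of $\gamma$, the function $D_m$ has the form
(\ref{eqn:D}), where $\cL$ is the closed convex cone generated by the $\lambda(\gamma)$.
Note that $\fa_+^*\subset\cL^\circ$.

\medskip

We recall the flow constructed in \cite{DMS2} (see also \cite[\S 1.2]{GLW}). Fix
$\varphi\in\cL^\circ$. There is an $A$-invariant open subset of $G/M$ on which $\Gamma$
acts freely and properly discontinuously, and such that $H=\exp(\ker\varphi)$ acts
freely and properly on the quotient $\cM$. Then $\cN=\cM/H$ is a real analytic manifold
of dimension $2d+1$. The flow induced on $\cN$ by $A/H\cong\RR$ satisfies Axiom A, with a
single compact basic set $\cK$, and its primitive periodic orbits correspond to the
primitive conjugacy classes of $\Gamma$. The $A$-orbit lying over the orbit of $\gamma$
has period $\lambda(\gamma)$, and the linearized Poincar\'e map has the eigenvalues of
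$\cP_\gamma$.

Let $X$ generate this flow, and let $a_0\in\fa$ satisfy $\varphi(a_0)=1$. A section of
$\cM\to\cN$ gives coordinates $(x,y)\in\cN\times\ker\varphi$, in which $a_0$ acts by
$X+v(x)\cdot\partial_y$. The function $\tau=a_0-v:\cN\to\fa$ satisfies
$$
\varphi(\tau)=1\, ,\qquad\int_\gamma\tau=\lambda(\gamma)\, .
$$
The resonant states of \cite{GLW} in degree $m$ are the joint eigendistributions of
$\fa$ with outgoing support and unstable wave front set. In these coordinates they are
$e^{-s(y)}f(x)$, where $f$ is a distributional section of $\Lambda^mX^\perp$ with the same
two properties, $X^\perp\subset T^*\cN$ is the annihilator of $X$, and
$(X+s(\tau))f=0$. These $f$ are the Pollicott-Ruelle resonant states of $X$ with
potential $s(\tau)$. By the theory of Dyatlov and Guillarmou \cite[Theorems 2 and 4]{DG},
they exist exactly when the continuation of $D_m$ vanishes at $s$.

\begin{proposition}\label{prop:order}
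The function $D_m$ is entire, of order at most $2d+1$.
\end{proposition}

\begin{proof}
We use the following theorem of J\'ez\'equel \cite[Theorem 4]{J2}. Consider a basic set
of a Gevrey flow of index $\kappa>1$ on a compact manifold of dimension $2d+1$, and a
Gevrey lift $\Phi$ of the flow to a vector bundle. Then
$$
\exp\Big(-\sum_\gamma\sum_{k\geq 1}\frac1k\,
\frac{\tr\Phi_\gamma^k}{|\det(1-\cP_\gamma^k)|}\,e^{-kzT_\gamma}\Big)
$$
is an entire function of $z$ of order $\leq 1+2d\kappa$. Here $\gamma$ runs over the
primitive periodic orbits in the basic set, with period $T_\gamma$ and holonomy
$\Phi_\gamma$.

Fix $\kappa>1$. Using a partition of unity we choose a Gevrey section of $\cM\to\cN$, so
that $\tau$ is Gevrey. Let $\beta\in\fa^*$ be in the tube of convergence. Multiply the
natural lift of the flow to $\Lambda^mX^\perp$ by $\exp(-\int\beta(\tau))$. For
$\varphi'\in\fa^*$ close to $\varphi$ we have $\varphi'(\tau)>0$ near $\cK$, and we divide the
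generator of the lifted flow by this function. After this change of time $\cK$ is still
a basic set, the periods are $\varphi'(\lambda(\gamma))$, and the determinant above is
$D_m(\beta+z\varphi')$.

It remains to place $\cK$ in a compact manifold. Let $q\geq 0$ be a proper Gevrey
function on $\cN$, and let $q_0>\max_\cK q$ be a regular value. The manifold
$\{(x,t)\in\cN\times\RR\ |\ q(x)+t^2=q_0\}$ is compact, and its part $t>0$ is identified
with $\{q<q_0\}$. We pull back the bundle to it, and multiply the generator by a Gevrey
function which is supported in a small neighborhood of $\cK$ in this part and equals $1$
near $\cK$.

So $z\mapsto D_m(\beta+z\varphi')$ is entire of order $\leq 1+2d\kappa$ for all $\varphi'$
near $\varphi$. We apply lemma \ref{lem:lines} and let $\kappa\to 1$.
\end{proof}

\begin{definition}
The resonance variety $\sigma_m$ is the divisor of $D_m$. We denote its volume
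$V_{D_m}$ by $V_m$.
\end{definition}

By the preceding discussion, the support of $\sigma_m$ is the resonance spectrum
$\sigma^{(m)}_{\rm RS}$ of \cite{GLW}. The variety $\sigma$ of the introduction is
$\sigma_0$.

\begin{theorem}\label{thm:trace} {\bf (Trace formula)}
Let $\Gamma$ be a torsion-free, non-elementary $P$-Anosov subgroup, and let
$0\leq m\leq 2d$. Let $\varphi\in\cL^\circ$ be a unit vector and $\beta\in\fa^*$. For every
$h\in C_c^\infty(\{\varphi>0\})$,
$$
\frac{1}{(2\pi)^{r-1}}\int_{\varphi^\perp}\
\sum_{s\in\sigma_m\cap(\beta+i\theta+\CC\varphi)}\hat h(s)\,d\theta
=\sum_\gamma\sum_{k\geq 1}\varphi(\lambda(\gamma))\,w_m(\gamma^k)\,h(k\lambda(\gamma))\, .
$$
The points $s$ are counted with their intersection multiplicity, $\gamma$ runs over the
primitive conjugacy classes, and the left hand side converges absolutely.
\end{theorem}

\begin{proof}
By proposition \ref{prop:order}, we can apply lemma \ref{lem:measure} and theorem
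\ref{thm:poisson} to $D_m$. Its frequencies are the $k\lambda(\gamma)$, with coefficients
$w_m(\gamma^k)/k$.
\end{proof}

For $\varphi\in\fa_+^*$ this is an identity of distributions on the whole chamber $\fa_+$.

\section{First applications}

\subsection{Jordan spectrum}

The weights $w_0$ are positive, so in degree $0$ no term of the trace formula is
cancelled.

\begin{corollary}
The resonance variety $\sigma_0$ and the measure
$\sum_{\gamma,k}k^{-1}w_0(\gamma^k)\,\delta_{k\lambda(\gamma)}$ determine each other. In
particular, $\sigma_0$ determines the set of Jordan projections of $\Gamma$.
\end{corollary}

\begin{proof}
The measure determines $D_0$. For the converse, take $\varphi\in\fa_+^*$ in theorem
\ref{thm:trace} and divide by $\varphi$.
\end{proof}

\subsection{Resonances in tubes}

The argument by which Guillop\'e and Zworski \cite{GZ2} count resonances in strips can
now be carried out in any rank.

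\begin{theorem}\label{thm:tube}
Let $\Gamma$ be as in theorem \ref{thm:trace}, and let $\epsilon>0$. Then
$V_m(B_R)=O(R^{2d+2r-1+\epsilon})$. Moreover, there is $a>0$ such that, for all large $R$,
$$
V_0\big(\{s\in B_R\ |\ |\Re s|\leq a\}\big)\geq R^{r-\epsilon}\, .
$$
\end{theorem}

\begin{proof}
The upper bound follows from proposition \ref{prop:order} and lemma \ref{lem:upper}. For
the lower bound, fix a primitive element $\gamma$, a unit vector $\varphi\in\cL^\circ$, and
$\psi\in C_c^\infty(\fa)$ with $\psi\geq 0$ and $\psi(0)=1$. For $\eta>0$ small and $T$ large,
take
$$
k=\lceil\eta\log T\rceil\, ,\qquad h(x)=\psi\big(T(x-k\lambda(\gamma))\big)\, .
$$
Let $\beta\in\varphi^\perp$, $|\beta|\leq 1$. In what follows $c,C>0$ are independent of
$\eta$, $\beta$, $a$ and $T$. Keeping one term on the right hand side of the trace formula,
we get
$$
\int\hat h\ d\nu_{\varphi,\beta}\geq\varphi(\lambda(\gamma))\,w_0(\gamma^k)\geq c\,T^{-C\eta}\, .
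$$
On the support of $h$ we have $\varphi(x)\geq ck$ and $|x|\leq Ck$. So, for
$s=\beta+i\theta+z\varphi$ with $\Re z\leq t_0$, integration by parts gives
$$
|\hat h(s)|\leq C_N\,T^{-r+C\eta}\,(1+|s|/T)^{-N}\, ,
$$
with an extra factor $T^{-c\eta a}$ when $\Re z\leq -a/2$. By lemma \ref{lem:measure}, the
region $\Re z\leq -a/2$ contributes $O(T^{2d+1+C\eta-c\eta a})$ to the integral, which is
negligible if $a=a(\eta)$ is large. The region $|s|\geq T^{1+\eta}$ contributes less than
any power of $T$. Increasing $a$ if necessary, the remaining points lie in
$$
B=\{|s|\leq T^{1+\eta},\ |\Re s|\leq a\}\, ,
$$
and therefore $\nu_{\varphi,\beta}(B)\geq c\,T^{r-C\eta}$.

Finally, $(2\pi)^{r-1}\int_{\varphi^\perp}\nu_{\varphi,\beta}(B)\,d\beta$ is the volume, with
multiplicities, of the orthogonal projection of $\sigma_0\cap B$ along $\CC\varphi$. It is
at most $V_0(B)$. We conclude by taking $R=T^{1+\eta}$ and $\eta$ small.
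\end{proof}

\section{Transfer operators}\label{sec:transfer}

From now on $\Gamma$ is a free group of rank at least $2$, or the fundamental group of a
closed orientable surface of genus at least $2$. Its Euler characteristic $\chi(\Gamma)$ is
negative. We fix the degree $m$.

\begin{definition}
A coding of $\Gamma$ is a finite directed graph, in which every vertex has an outgoing
edge, together with a label $g_e\in\Gamma$ for each edge $e$, such that:
\begin{enumerate}
\item For the infinite paths $e_1e_2\ldots$, the sequences $g_{e_1}\cdots g_{e_n}$ are
quasi-geodesic rays with uniform constants.
\item After discarding finitely many elements on each side, the product of the labels gives
a bijection from the primitive cycles of the graph to the primitive conjugacy classes of
$\Gamma$.
\end{enumerate}
\end{definition}

For a free group we take as vertices the free generators and their inverses, with an edge
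$a\to b$, labeled $a$, whenever $b\neq a^{-1}$.

For a surface group we take the Bowen-Series coding \cite{BS}. Realize $\Gamma$ as the
Fuchsian group of a regular $4g$-gon. There is a partition of the circle into arcs
$I_i=[x_i,x_{i+1}[$, and there are side pairings $g_i$, which generate $\Gamma$, such that
each $g_i^{-1}I_i$ is a union of consecutive arcs of the partition. The vertices are the
arcs, with an edge $i\to j$, labeled $g_i$, whenever $I_j\subset g_i^{-1}I_i$. The words read
along paths are shortest words, which gives (1), and (2) is the classical coding of closed
geodesics (see \cite{S1,S2,Po}).

The \emph{$l$-block graph} of a coding has as vertices the paths of length $l$. For each
path $e_1\ldots e_{l+1}$ it has an edge from $e_1\ldots e_l$ to $e_2\ldots e_{l+1}$, labeled
$g_{e_1}$. It is again a coding, with the same cycles.

\medskip

Let $\cF_\CC=G_\CC/P_\CC$ be the complex flag manifold, let $K<G$ be a maximal compact
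subgroup, and let $\fn^-$ be the nilpotent algebra opposite to $\fn$. Each $k\in K$ defines a
chart $\fn^-_\CC\to\cF_\CC$, $y\mapsto k\exp(y)P_\CC$, in which the real points are those of
$\cF$.

\begin{lemma}\label{lem:contraction}
For $l$ large, we can assign to each vertex $i$ of the $l$-block graph an element
$k_i\in K$ and a Euclidean norm on $\fn^-$, and choose $\epsilon>0$, with the following
property. Let $U_i\subset\fn^-_\CC$ be the ball of radius $\epsilon$ for the associated
Hermitian norm. For every edge $e:i\to j$, the expression $f_e$ of $g_e$ in the charts $k_j$
and $k_i$ is holomorphic near $\overline{U_j}$, and
$$
f_e(\overline{U_j})\subset U_i\, ,\qquad\sup_{U_j}\|df_e\|<1\, .
$$
\end{lemma}

\begin{proof}
The infinite paths $p=e_1e_2\ldots$ form a compact space, with shift $S$. Put
$g_n(p)=g_{e_1}\cdots g_{e_n}$ and $\xi_p=\xi(\lim g_n(p))$. This point depends continuously
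on $p$, and $\xi_p=g_{e_1}\xi_{Sp}$. By (\ref{eqn:expansion}) there is $n_0$ such that
$|d(g_{n_0}(p)^{-1})v|\geq 2|v|$ for all $p$ and all $v\in T_{\xi_p}\cF$. The norms
$$
|v|_p^2=\sum_{n=0}^{n_0-1}|d(g_n(p)^{-1})v|^2
$$
are continuous in $p$, and satisfy $|d(g_{e_1}^{-1})v|_{Sp}^2\geq|v|_p^2+3|v|^2$. Hence, for
some $\kappa<1$, all the maps $dg_{e_1}:T_{\xi_{Sp}}\cF\to T_{\xi_p}\cF$ have norm
$\leq\kappa$.

Extend each path $i$ of length $l$ to an infinite path $p_i$. Choose $k_i$ with
$k_iP=\xi_{p_i}$, and transport the norm $|\cdot|_{p_i}$ to $\fn^-$ by the chart. For an edge
$e:i\to j$, the paths $Sp_i$ and $p_j$ share their first $l-1$ edges. So, as $l\to\infty$, we
have $f_e(0)\to 0$ and $\|df_e(0)\|\leq\kappa+o(1)$, uniformly in $e$. Since $K$ is compact
and there are finitely many labels, for $l$ large the $f_e$ are holomorphic and uniformly
bounded on a fixed neighborhood of $0$. Fix $\kappa<\kappa'<1$. We choose first $\epsilon$ and
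then $l$ so that $\|df_e\|\leq\kappa'$ on $U_j$ and $|f_e(0)|<(1-\kappa')\epsilon$.
\end{proof}

We work with this graph. The algebraic characters of $P$ defined over $\RR$ form a lattice in
$\fa^*$, through the formula $|\omega(p)|=e^{\omega(x)}$ for $p\in Me^xN$. Let
$\Xi\subset\fa^*$ be the sublattice of their squares. For an edge $e:i\to j$ and $y\in U_j$,
define $p_e(y)\in P_\CC$ by
$$
g_e\,k_j\exp(y)=k_i\exp(f_e(y))\,p_e(y)\, .
$$
For $\omega\in\Xi$, the function $\omega(p_e(y))$ is holomorphic and non-zero near the ball
$\overline{U_j}$, and positive at real points. So there is a bounded holomorphic map
$b_e:U_j\to\fa_\CC$, real at real points, such that
\begin{equation}\label{eqn:cocycle}
\omega(p_e(y))=e^{\omega(b_e(y))}\, ,\qquad\omega\in\Xi\, .
\end{equation}

To obtain the square in the denominator of (\ref{eqn:weight}), we pass to the tangent bundle.
Let
$$
\Omega_i=U_i\times U_i\, ,\qquad F_e(y,v)=\big(f_e(y),df_e(y)v\big)\, ,
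$$
so that $F_e(\overline{\Omega_j})\subset\Omega_i$. Let
${\mathcal E}=\Lambda^m(T\cF_\CC\oplus T^*\cF_\CC)$, which is trivialized by the charts. The
pull-back by $g_e$ acts on ${\mathcal E}$ through the matrix
$M_e(y)=\Lambda^m\big(df_e(y)^{-1}\oplus df_e(y)^T\big)$. Let $\cH$ be the direct sum over $i$ of
the spaces of square integrable holomorphic functions on $\Omega_i$ with values in the fiber
of ${\mathcal E}$. The transfer operator on $\cH$ is
$$
(L_su)_j(y,v)=\sum_{e:i\to j}e^{-(s+2\rho)(b_e(y))}\,M_e(y)\,u_i(F_e(y,v))\, .
$$
For an entire function $F$, we denote by $\ord_sF$ its order of vanishing at $s$.

\begin{proposition}\label{prop:fredholm}
The operators $L_s$ form a holomorphic family of trace class operators. The function $D_m$ has
growth $2d+1$, and
$$
\ord_sD_m\geq\dim\ker(1-L_s)-C(1+|s|)^{2d-1}\, .
$$
For a free group we can take $C=0$.
\end{proposition}

\begin{proof}
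We follow Ruelle \cite{R} and Fried \cite{F1}. Choose $t<1$ such that
$F_e(\overline{\Omega_j})\subset t\Omega_i$ for all edges. Then $L_s$ is the restriction from
the $\Omega_i$ to the $t\Omega_i$, followed by an operator which is holomorphic in $s$ and has
norm $\leq e^{C(1+|s|)}$. Homogeneous polynomials of different degrees are orthogonal on these
domains, and the restriction multiplies the norm in degree $q$ by $t^{q+2d}$. So the $n$-th
singular value of $L_s$ is at most $\exp(C(1+|s|)-c\,n^{1/2d})$. Hence $L_s$ is of trace class,
and
$$
\log|\det(1-L_s)|\leq\sum_{n\geq 1}\log\Big(1+e^{C(1+|s|)-c\,n^{1/2d}}\Big)
\leq C'(1+|s|)^{2d+1}\, .
$$

If $F$ maps a bounded domain into a compact subset of itself, and $M$ is a bounded holomorphic
matrix, the operator $u\mapsto M\cdot u\circ F$ has trace $\tr M(x)/\det(1-dF(x))$, where $x$ is
the fixed point of $F$ (see \cite{R,BJ}). Let $e_1\ldots e_n$ be a closed path, and
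$\gamma=g_{e_1}\cdots g_{e_n}$. The contraction $f_{e_1}\circ\cdots\circ f_{e_n}$ preserves the real
points, so its fixed point $y_0$ is real. It is the attracting fixed point of $\gamma$ in $\cF$.
The fixed point of $F_{e_1}\circ\cdots\circ F_{e_n}$ is $(y_0,0)$, where the derivative is
$J_\gamma\oplus J_\gamma$. By (\ref{eqn:cocycle}), the sum of the $b_e$ along the orbit of $y_0$ is
$\lambda(\gamma)$. Using (\ref{eqn:weight}) we get
$$
\tr L_s^n=\sum_{e_1\ldots e_n\ {\rm closed}}w_m(\gamma)\,e^{-s(\lambda(\gamma))}\, .
$$
Therefore, for $\Re s$ far inside $\cL^\circ$, $\det(1-L_s)$ is the product of the $E_\gamma(s)$
over the primitive cycles. By property (2) of the coding,
\begin{equation}\label{eqn:factor}
D_m(s)=\det(1-L_s)\prod_{\iota}E_{\gamma_\iota}(s)^{\pm 1}\, ,
\end{equation}
where the product is finite. It is empty for a free group.

Let $\zeta\in\CC^{2d}$ be the list of the eigenvalues of $J_\gamma\oplus J_\gamma$. Expanding
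(\ref{eqn:weight}), we find
$$
E_\gamma(s)=\prod_\mu\prod_{\alpha\in\NN^{2d}}
\big(1-\mu\,\zeta^\alpha e^{-(s+2\rho)(\lambda(\gamma))}\big)\, ,
$$
where $\mu$ runs over the eigenvalues of $\Lambda^m\cP_\gamma$. Since $0<|\zeta_i|<1$, this is an
entire function of growth $2d+1$. Its factors vanish to order at most $1$. A factor vanishing at
$s$ has $|\alpha|\leq C(1+|s|)$, and $\alpha_{2d}$ is determined by $s$, $\mu$ and the other
$\alpha_i$. So $\ord_sE_\gamma\leq C(1+|s|)^{2d-1}$. By (\ref{eqn:factor}), proposition
\ref{prop:order} and lemma \ref{lem:upper}, the function $D_m$ has growth $2d+1$.

Finally, let $\Pi$ be the orthogonal projection onto $\ker(1-L_s)$. On any complex line through
$s$ we can write $1-L_{s+zs'}=Q(z)(1-\Pi+z\Pi)$, where $Q(z)-1$ is holomorphic and of trace class.
Taking determinants, $\ord_s\det(1-L)\geq\dim\ker(1-L_s)$. The result follows from
(\ref{eqn:factor}).
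\end{proof}

\section{Topological resonances}\label{sec:topological}

We now construct fixed vectors of $L_s$. The first step depends only on the abstract group
$\Gamma$. For free groups, it is the mechanism behind the factor $(1-u^2)^{-\chi}$ in the
Ihara-Bass formula \cite{Ba}.

\begin{lemma}\label{lem:fixed}
Let $W$ be a finite dimensional complex representation of $\Gamma$. The families $(u_i)$ of
vectors of $W$, indexed by the vertices of the $l$-block graph, which satisfy
\begin{equation}\label{eqn:fixed}
u_j=\sum_{e:i\to j}g_e^{-1}u_i\qquad\text{for all }j\, ,
\end{equation}
form a space of dimension at least $|\chi(\Gamma)|\dim W$.
\end{lemma}

\begin{proof}
The system is square, so we may count instead the solutions of the transposed system
\begin{equation}\label{eqn:transposed}
\mu_i=\sum_{e:i\to j}g_e\,\mu_j\, ,\qquad\mu_i\in W^*\, .
\end{equation}
It is enough to do so for the original graph. Indeed, a solution $\mu$ there gives a solution on
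the $l$-block graph, whose value at a path $e_1\ldots e_l$ ending at $j$ is
$g_{e_1}\cdots g_{e_l}\mu_j$. We recover $\mu_i$ by summing these values over the paths that start
at $i$. Let $n=\dim W$.

If $\Gamma$ is free of rank $k$, the system is $\mu_a=a\sum_{b\neq a^{-1}}\mu_b$. It holds as soon
as $\sum_b\mu_b=0$ and $\mu_a=-a\,\mu_{a^{-1}}$ for all $a$. The second condition is the same for $a$
and $a^{-1}$. Thus we impose $(k+1)n$ equations on $2kn$ unknowns, and we get $(k-1)n$ independent
solutions.

Let now $\Gamma$ be a surface group of genus $g$. Let $Y$ be the union of the $\Gamma$-orbits of the
endpoints $x_i$ in the circle. Consider the vector space of pairs $(c,\phi)$, where $c:\Gamma\to W^*$
is a cocycle and $\phi:Y\to W^*$ satisfies
$$
\phi(\gamma x)=\gamma\,\phi(x)+c(\gamma)\, .
$$
Since $\Gamma$ has $2g$ generators and one relation, the cocycles form a space of dimension at least
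$(2g-1)n$. On each orbit, $\phi$ is given by its value at one point. The stabilizer of this point is
trivial or cyclic, so the orbit adds $n$ unknowns and at most $n$ equations. Hence the space of pairs
has dimension at least $(2g-1)n$.

Put $\mu_i=\phi(x_{i+1})-\phi(x_i)$. As $g_i^{-1}I_i$ is a union of consecutive arcs,
$$
g_i^{-1}\mu_i=\phi(g_i^{-1}x_{i+1})-\phi(g_i^{-1}x_i)=\sum_{j\,:\,i\to j}\mu_j\, ,
$$
which is (\ref{eqn:transposed}). Suppose that $\mu=0$. Then $\phi$ takes the same value $\phi_0$ at all
the endpoints. Since $g_i^{-1}x_i$ is an endpoint, $c(g_i)=\phi_0-g_i\phi_0$. The $g_i$ generate
$\Gamma$, so $\phi_0$ determines $c$, and then $\phi$. The kernel of $(c,\phi)\mapsto\mu$ has therefore
dimension at most $n$, and we get $(2g-2)n$ independent solutions.
\end{proof}

For $\omega\in\Xi$, let $\cO(\omega)$ be the line bundle on $\cF_\CC$ whose sections are the functions
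on $G_\CC$ with $\phi(gp)=\omega(p)\phi(g)$. Fix $\omega\in\Xi\cap\fa_+^*$. By the Borel-Weil theorem,
$\cO(\omega)$ is very ample. For $n\geq 1$ consider the finite dimensional representation of $G$
$$
W_n=\bigoplus_{q=0}^{n}H^0\big(\cF_\CC,\ \cO(n\omega)\otimes{\mathcal E}\otimes
\operatorname{Sym}^qT^*\cF_\CC\big)\, .
$$
We regard its elements as sections of $\cO(n\omega)\otimes{\mathcal E}$ over the total space of
$T\cF_\CC$, polynomial along the fibers.

\begin{lemma}\label{lem:sections}
There is $c>0$ such that $\dim W_n\geq c\,n^{2d}$ for all large $n$.
\end{lemma}

\begin{proof}
Let $t$ be a non-zero section of $\cO(\omega)$. The set $\{t\neq 0\}$ is an affine variety. Choose on it
a non-zero algebraic section $\phi$ of ${\mathcal E}$, and algebraically independent regular functions
$y_1,\ldots,y_d$. Their differentials are generically independent, so the $2d$ functions $y_i,dy_i$ on
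the tangent bundle are algebraically independent. For some $q\geq 1$, the products $t^q\phi$, $t^qy_i$
and $t^qdy_i$ extend to $\cF_\CC$. Then the sections
$$
t^n\,y^\alpha(dy)^{\alpha'}\phi\, ,\qquad|\alpha|+|\alpha'|\leq n/q-1\, ,
$$
belong to $W_n$, and they are linearly independent.
\end{proof}

\begin{theorem}\label{thm:topological}
Let $\omega\in\Xi\cap\fa^*_+$ and $s_n=-2\rho-n\omega$. Then
$$
\ord_{s_n}D_m\geq|\chi(\Gamma)|\dim W_n-O(n^{2d-1})\, .
$$
In particular, for some $c>0$ and all large $n$, the resonance variety $\sigma_m$ has multiplicity at
least $c\,n^{2d}$ at $s_n$.
\end{theorem}

\begin{proof}
Trivialize $\cO(n\omega)$ over $U_i$ by evaluating sections at $k_i\exp(y)$. Restriction to $\Omega_i$
then embeds $W_n$ in the $i$-th summand of $\cH$. Let $e:i\to j$ be an edge. If $\phi\in W_n$ is
represented by $u$ on $\Omega_i$, then by (\ref{eqn:cocycle}) its pull-back $g_e^{-1}\phi$ is represented
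on $\Omega_j$ by
$$
e^{n\omega(b_e(y))}\,M_e(y)\,u(F_e(y,v))\, .
$$
This is the term of $L_{s_n}$ corresponding to $e$. So the solutions of (\ref{eqn:fixed}), for $W=W_n$,
embed in $\ker(1-L_{s_n})$. We conclude by lemmas \ref{lem:fixed} and \ref{lem:sections} and proposition
\ref{prop:fredholm}.
\end{proof}

\begin{remark}
The points $s_n$ do not depend on the representation. For a closed hyperbolic surface and $m=0$, we have
$\cF_\CC={\mathbb P}^1$, and we can take $\cO(\omega)=T{\mathbb P}^1$. Then $s_n=-n-1$ and
$\dim W_n=(n+1)^2$. The Selberg zeta function vanishes to order $(2g-2)(2k+1)$ at $-k$ for $k\geq 1$, so
the order of $\prod_{j\geq 1}Z(z+j)$ at $s_n$ is $(2g-2)(n+1)^2+O(1)$. The main term in theorem
\ref{thm:topological} is thus exact in this case.
\end{remark}

\section{Volume of the resonance variety}

\begin{theorem}\label{thm:volume}
Let $\Gamma<G$ be a $P$-Anosov subgroup which is free of rank at least $2$, or isomorphic to the
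fundamental group of a closed orientable surface of genus at least $2$. Let $0\leq m\leq 2d$, and let
$\cU\subset\fa_+^*$ be a non-empty open convex cone. There are $c,C>0$ such that, for all large $R$,
$$
c\,R^{2d+2r-1}\leq V_m\big(\{s\in B_R\ |\ \Im s\in\cU\}\big)\leq V_m(B_R)\leq C\,R^{2d+2r-1}\, .
$$
\end{theorem}

\begin{proof}
By proposition \ref{prop:fredholm}, the function $D_m$ has growth $2d+1$, and lemma \ref{lem:upper} gives
the upper bound. Since $\Xi$ is a lattice, we can choose $\omega\in\Xi\cap\cU\subset\cL^\circ$. By theorem
\ref{thm:topological}, the function $z\mapsto D_m(-2\rho+z\omega)$ vanishes to order $\gg n^{2d}$ at $z=-n$
for all large $n$. So it has $\gg R^{2d+1}$ zeros in $|z|\leq R$. The lower bound follows from proposition
\ref{prop:lower}.
\end{proof}

\begin{remark}
The lower bound does not count the real points $s_n$. Nor does it count the hyperplanes $\{s(x)=c\}$, with
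$x\in\fa$ and $c\in\RR$, which would be the natural analogues of the trivial zeros. Indeed, if such a
hyperplane has a point with $\Im s=\varphi\in\cL^\circ$, then $\varphi(x)=0$. It then contains a complex line
with direction $\varphi$, and by (\ref{eqn:limit}) it is not contained in $\sigma_m$.
\end{remark}

\begin{remark}
When $P$ is maximal, $r=1$ and the resonances are the Pollicott-Ruelle resonances of an analytic flow in
dimension $2d+1$. Theorem \ref{thm:volume} says that $\asymp R^{2d+1}$ of them are non-real and have modulus at
most $R$. So the exponent in the general upper bound for analytic flows is attained by all the flows
considered in this section. They include those of the projective Anosov representations of free and surface
groups, and those of the Schottky groups of complex and quaternionic hyperbolic spaces.
\end{remark}

\begin{remark}
We have not proved that $V_m(B_R)/R^{2d+2r-1}$ converges. Nor have we proved the sharp lower bound for other
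hyperbolic groups. In view of \cite{Pe}, it is natural to expect it at least when $\chi(\Gamma)\neq 0$.
\end{remark}

\end{document}
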